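\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\ol}{\overline}
\newcommand{\bcube}{{\ol{\square}}}
\newcommand{\by}{\xrightarrow}
\newcommand{\iso}{\by{\sim}}
\newcommand{\Alg}{\mathbf{Alg}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\ulMP}{\mathbf{\underline{M}Sm}}
\newcommand{\ulMDM}{\mathbf{\underline{M}DM}}
\newcommand{\MDM}{\mathbf{MDM}}
\newcommand{\eff}{{\mathrm{eff}}}
\DeclareMathOperator{\Hom}{Hom}
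\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Cone}{Cone}
\renewcommand{\lim}{\operatornamewithlimits{\varprojlim}}
\newcommand{\colim}{\operatornamewithlimits{\varinjlim}}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[lemma]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[Motives with modulus and THH]{Motives with modulus and topological Hochschild homology}
\author{Claude}
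\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relations defining motives with modulus force the reduced cohomology of $(\P^1,2\infty)$ to be an $\sO$-module which verifies a Liouville theorem. Among $K$-theory modules with this property and the projective line formula, the free one is topological Hochschild homology. Over motivic cohomology, it is the associated graded of the motivic filtration on $\THH$. We deduce that the $K$-linear operations on $\THH$ of smooth schemes are generated by the scalars and the circle action.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Voevodsky's category of motives over a field $k$ has a presentation by generators and relations \cite{voetri}. One of the relations, $\A^1$-invariance, kills the additive group. The theory of motives with modulus \cite{kmsy} is designed to retain it. Its generators are the modulus pairs $\sX$, and the cohomology theories $F$ which it represents obey two relations:
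\begin{description}
\item[$\bcube$-invariance] $F(\sX)\iso F(\sX\otimes\bcube)$, where $\bcube=(\P^1,\infty)$;
\item[Mayer-Vietoris] $F$ carries elementary Nisnevich squares to cartesian squares.
\end{description}
Kahn and Miyazaki \cite{km} showed how to express the second one by ``MV squares'' of proper modulus pairs.

The first generator which escapes Voevodsky's theory is $(\P^1,2\infty)$, whose generalised Jacobian is $\mathbb{G}_a$. For a smooth $k$-algebra $R$, set
\[F_+(R)=\fib\big(F(\P^1_R,2\infty)\by{0^*}F(\Spec R,\emptyset)\big).\]
We call $F_+$ the \emph{additive part} of $F$. The computations of additive zero-cycles by Bloch-Esnault and R\"ulling \cite{be,rulling} suggest that it has to do with absolute differential forms.

What structure do the relations impose on $F_+$, in all degrees and with integral coefficients? The answer comes in two steps. Say that a Nisnevich sheaf of complexes of $\sO$-modules $E$ is a \emph{Liouville sheaf} if the homogeneous coordinates induce isomorphisms
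\[E(R)^{n+1}\iso R\Gamma(\P^n_R,E\otimes_\sO\sO(1))\]
for all $R$ and $n$. In words: a class on $\A^n$ with at most a simple pole at infinity is an affine function.

\begin{Th}\label{T1}
Let $F$ be a presheaf of spectra on modulus pairs which verifies the two relations above. Then $F_+$ has a canonical structure of $\sO$-module, for which it is a Liouville sheaf.
\end{Th}

The second step, which is our main result, identifies the free Liouville sheaf once the Tate twist has been inverted. It is not limited to base fields. We consider a map of presheaves of graded commutative ring spectra $A\to T$ on smooth $k$-algebras, in one of two cases:
\begin{enumerate}
\item[(K)] $k$ is any commutative ring; $A(n)=K$ is algebraic $K$-theory and $T(n)=\THH$ is topological Hochschild homology, for all $n\in\Z$.
\item[(Z)] $k$ is a field or a Dedekind domain; $A(n)=\Z(n)[2n]$ is motivic cohomology and $T(n)=\gr^n\THH$ is the $n$-th graded piece of the motivic filtration of \cite{bms,morin,bl}.
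\end{enumerate}
Up to shift, the $p$-completion of $\gr^n\THH$ is the $n$-th Nygaard graded piece of absolute prismatic cohomology. An \emph{$A$-theory} is a graded Liouville sheaf $E$ of $A\otimes\sO$-modules which verifies the projective line formula $E(n)(\P^1_R)=E(n)(R)\oplus E(n-1)(R)$; see Definition \ref{d-theory}.

\begin{Th}\label{T2}
In both cases, $T$ is the free $A$-theory on one generator: for any $A$-theory $E$, evaluation at $1$ is an isomorphism
\[\Hom_{A\otimes\sO}(T,E)\iso E(0)(k).\]
Moreover:
\begin{enumerate}
\item The $A\otimes \sO$-module structure of an $A$-theory extends uniquely to a $T$-module structure.
\item The functor $N\mapsto T\otimes_{T(k)}N$ is an equivalence from graded $T(k)$-modules to quasi-coherent $A$-theories.
\item Let $F$ be as in Theorem \ref{T1}, graded, provided with an action of $A$, and verifying the projective line formula. Then $F_+$ is a $T$-module.
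\end{enumerate}
\end{Th}

Thus the additive part of such an $F$ is acted upon by differential forms but also, in characteristic $p$, by B\"okstedt's element. With the help of a theorem of Annala and Iwasa \cite{ai}, $K$-theory may be removed from the statement:

\begin{Cor}\label{C3}
Let $k$ be a regular noetherian ring, for example $\Z$. On smooth $k$-schemes, $\THH$ is the free Nisnevich sheaf $E$ of $\sO[\Pic]$-modules such that, for all $R$ and $n$:
\begin{enumerate}
\item $R\Gamma(\P^n_R,E)=\bigoplus_{i=0}^nE(R)\,(1-[\sO(-1)])^i$;
\item $R\Gamma(\P^n_R,E\otimes\sO(1))=\bigoplus_{i=0}^nE(R)\,x_i$.
\end{enumerate}
\end{Cor}

Here $\sO[\Pic]$ is the complex of chains on the Picard stack with coefficients in $\sO$. This is a presentation of $\THH$ by generators and relations in terms of chain complexes: neither the sphere spectrum nor the circle occurs in it. The circle is recovered by our last result.

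\begin{Th}\label{T4}
Assume that we are in Case {\rm (K)}, or in Case {\rm (Z)} with $k$ a field. Let $d$ be Connes' operator on $T$. Any $A$-linear map from $T$ to an $A$-theory $E$ is uniquely of the form $f_0+f_1\circ d$, with $f_0$ and $f_1$ linear over $A\otimes\sO$; that is,
\[\Hom_A(T,E)\simeq E(0)(k)\oplus E(-1)(k)[1].\]
In particular, $\Lambda=\End_K(\THH)$ is the twisted group algebra of $S^1$ over $\THH(k)$, and $\TC^-(R)=\Hom_\Lambda(\THH(k),\THH(R))$.
\end{Th}

Let us explain the proofs. Theorem \ref{T1} is proven in \S\ref{s-add}. The $\sO$-module structure comes from a single MV square on a blow-up of $\P^a\times\P^b$, and the Liouville property from the blow-up of the origin of $\A^n$.

Theorem \ref{T2} rests on two statements, which may be simplified as follows.
\begin{quote}
(A) If $E$ is an $A$-theory, the Mayer-Vietoris boundary of $\P^1$ yields a residue map from the value of $E$ on the henselization of $R[t]$ to $E(R)$, of weight one under rescaling of $t$.
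\end{quote}
\begin{quote}
(B) If $E$ is a Liouville sheaf, a natural transformation from any functor of vector bundles $M$ to the functor $E(R)\otimes_RM$ may be prescribed arbitrarily on line bundles and their isomorphisms, and is determined by this restriction.
\end{quote}
We call (B) the ``splitting principle''; see Theorem \ref{t-split}. Given a class in $E(k)$, (A) produces a map from the $K$-theory of the germ of a line bundle to $E$. By (B), it extends to germs of vector bundles. Since the target is additive, it then factors through the linearisation of $K$-theory, which is $\THH$ by the theorem of Dundas and McCarthy \cite{dm}. The formal part of this argument is in \S\ref{s-red}, the splitting principle is proven in \S\ref{s-split}, and the linearisation is carried out in \S\ref{s-key}. In Case (Z) it uses the Nygaard filtration.

The model for Theorem \ref{T2} is the universal property of $K$-theory in \cite{ai}, whose proof is different (it goes through the cohomology of the stack of vector bundles). On the side of modulus theory, the closest result is the construction of the de Rham-Witt sheaves by Koizumi and Miyazaki \cite{kom}, which concerns a single homology sheaf and uses transfers. Ramzi \cite{ramzi} showed that the endomorphisms of $\THH$ as a functor on \emph{all} stable $\infty$-categories are generated by the circle; Theorem \ref{T4} only assumes naturality on smooth commutative algebras. We make no claim on the higher moduli $(\P^1,m\infty)$, and we do not compute Hom groups in $\MDM^\eff$.

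\section{Review of modulus pairs and trace maps}

Throughout, modules, limits and tensor products are taken in the $\infty$-categorical sense. We write $\Sp$ for spectra, and $\Hom$ for mapping spectra in stable $\infty$-categories.

\subsection{Modulus pairs}
Let $k$ be a field. We follow \cite[\S1]{km} and \cite[\S\S1, 2]{kmsy}. A \emph{modulus pair} $\sX=(X,D)$ consists of a separated $k$-scheme of finite type $X$ and an effective Cartier divisor $D$ such that $\sX^\circ=X-D$ is smooth. A morphism $(X,D)\to(X',D')$ is a morphism of the interiors such that the closure of its graph is proper over $X$, and $D\ge D'$ on the normalization of this closure. This defines the category $\ulMP$. If $f:X'\to X$ is proper, is an isomorphism over $\sX^\circ$, and $f^*D$ is defined, then $(X',f^*D)\to(X,D)$ is an isomorphism in $\ulMP$. One sets
\[(X,D)\otimes(X',D')=(X\times X',D\times X'+X\times D').\]
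An \emph{elementary Nisnevich square} is one on the total spaces, all divisors being pulled back from the base.

A \emph{theory with modulus} is a functor $F:\ulMP^{\mathrm{op}}\to\Sp$ with $F(\emptyset)=0$ which verifies the two relations of the introduction. Any object of $\ulMDM^\eff$, in particular of $\MDM^\eff$, defines one. By $\bcube$-invariance, the restrictions at $0$ and $1$ of a morphism $\sX\otimes\bcube\to\sY$ induce homotopic maps on $F$.

\subsection{Liouville sheaves}
Let now $k$ be any commutative ring, and $\Alg$ the category of smooth $k$-algebras. A \emph{presheaf} is a functor $E:\Alg\to\Sp$. We extend it to ind-smooth algebras by filtering colimits, and to smooth schemes $X$ by $E(X)=\lim_{\Spec R\to X}E(R)$. It is a \emph{sheaf} if this extension verifies Nisnevich descent. Let $\sO$ be the presheaf $R\mapsto R$. For an $\sO$-module $E$ and a vector bundle $V$ on $X$, we set
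\[E(X,V)=\lim_{\Spec R\to X}E(R)\otimes_RV(R).\]
We say that $E$ is \emph{quasi-coherent} if $E(R)\otimes_RR'\iso E(R')$ whenever $R\to R'$ is \'etale; it is then a sheaf.

For a finitely generated projective $R$-module $M$, write $\P(M)=\Proj\Sym_RM$. By Zariski descent, a sheaf of $\sO$-modules $E$ is a Liouville sheaf if and only if
\begin{equation}\label{e-liouville}
E(R)\otimes_RM\iso E(\P(M),\sO(1))\quad\text{for all }R,M.
\end{equation}
In this case, $E(R_0\otimes_k-)$ is also a Liouville sheaf for any $R_0\in\Alg$.

\subsection{The rings $A$ and $T$}
In Case (K), $K$ is connective $K$-theory and $A\to T$ is the topological Dennis trace. A graded $A$-module is just a $K$-module. We set $c(L)=1-[L^{-1}]$ for a line bundle $L$.

In Case (Z), $A\to T$ is the associated graded of the trace for the motivic filtrations on $K$ \cite{em,bouis} and on $\THH$ \cite{morin}, \cite[\S6.4]{bl}. By \cite[Th. A]{bk}, $A$ is the classical motivic cohomology. We have $A(n)=T(n)=0$ for $n<0$ and $T(0)=\sO$. We let $c$ be the first Chern class.

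In both cases $T$ is a commutative $A\otimes\sO$-algebra, and $c$ is a pointed map $\Pic\to\Omega^\infty A(1)$. Thus a unit $u$ of a ring $S$ has a class $\{u\}\in\pi_1A(1)(S)$. Its image in $\pi_1T(1)(S)=\Omega^1_{S/\Z}$ is $\pm u^{-1}du$.

\begin{defn}\label{d-theory}
An \emph{$A$-theory} is a graded $A\otimes\sO$-module $E$ such that each $E(n)$ is a Liouville sheaf and, for all $R$ and $n$,
\begin{equation}\label{e-line}
(1,c(\sO(1))):E(n)(R)\oplus E(n-1)(R)\iso E(n)(\P^1_R).
\end{equation}
We write $E'$ for the $A$-theory given by $E'(n)=E(n-1)[1]$.
\end{defn}

\begin{lemma}\label{l-T}
$T$ is a quasi-coherent $A$-theory.
\end{lemma}

\begin{proof}
We have to show that certain maps of $T(\Z)$-modules are isomorphisms. These modules are bounded below, for the homotopy degree in Case (K) and for the grading in Case (Z), so we may check this after applying $-\otimes_{T(\Z)}\Z$. This replaces $T$ by $\HH(-/\Z)$ in Case (K), and by $\bigoplus_iL\Omega^i_{-/\Z}[i]$ in Case (Z) (see \cite[\S3]{morin}, \cite[\S6.4]{bl}). The first has a filtration with $i$-connective $i$-th step whose associated graded is the second. Now $L\Omega^i$ is quasi-coherent, and
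\[L\Omega^i(\P^n_R,\sO(m))=\bigoplus_{a+b=i}L\Omega^a_R\otimes_\Z R\Gamma(\P^n_\Z,\Omega^b(m)).\]
The Liouville property follows, since $R\Gamma(\P^n_\Z,\Omega^b(1))=0$ for $b>0$. In Case (Z), \eqref{e-line} follows from $R\Gamma(\P^1_\Z,\Omega^1)=\Z[-1]$; in Case (K) it holds because $\THH$ is a localising invariant.
\end{proof}

\subsection{Functors of vector bundles}
Let $\sV$ be the category of pairs $(R,M)$, with $R\in\Alg$ and $M$ a finitely generated projective $R$-module. A morphism $(R,M)\to(R_1,M_1)$ is a homomorphism $R\to R_1$ together with a linear map $R_1\otimes_RM\to M_1$. We have subcategories
\[\sL\subset\sV^s\subset\sV:\]
in $\sV^s$ the linear map is required to be surjective, and $\sL$ is the full subcategory of $\sV^s$ where $M$ has rank one. A presheaf will be viewed as a functor on $\sV$ which does not depend on $M$. For an $\sO$-module $E$, we set
\[E^\sharp(R,M)=E(R)\otimes_RM.\]

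A functor $G:\sV\to\Sp$ is \emph{reduced} if $G(R,0)=0$, and \emph{additive} if each $G(R,-)$ commutes with finite direct sums. A reduced functor has a linearisation $\partial G=\colim_jG^{[j]}[-j]$; its definition and properties are recalled in Appendix \ref{s-app}.

\section{The additive part of a theory with modulus}\label{s-add}

This section is devoted to the proof of Theorem \ref{T1}. Let $k$ be a field and $F$ a theory with modulus. For $(R,M)\in\sV$, let $X=\Spec R$, let $P=\P(R\oplus M)$ be the projective completion of $\Spec\Sym_RM$, and let $H\subset P$ be the hyperplane at infinity. If $v$ is a valuation centred on $P$, then
\begin{equation}\label{e-val}
v(H)=\max\big(0,\max_{m\in M}(-v(m))\big).
\end{equation}
Hence linear maps are admissible, and $(R,M)\mapsto(P,2H)$ is a functor $\sV^{\mathrm{op}}\to\ulMP$. Using the zero section, we get a reduced functor
\[G(R,M)=\fib\big(F(P,2H)\to F(X,\emptyset)\big),\qquad G(R,R)=F_+(R).\]
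By \eqref{e-val}, $(x,s)\mapsto sx$ is a morphism $(P,H)\otimes\bcube\to(P,H)$. So
\begin{equation}\label{e-contr}
F(X,\emptyset)\iso F(P,H),
\end{equation}
and the same holds for a vector bundle on any smooth scheme.

\begin{prop}\label{p-add}
The functor $G$ is additive.
\end{prop}

\begin{proof}
Let $M=M_1\oplus M_2$, and let $(P_i,H_i)$ be attached to $M_i$. We may assume $X$ connected and $M_i\ne0$. Let $Q$ be the blow-up of $P_1\times_XP_2$ along $H_1\times_XH_2$. The pull-back of $H_i$ is $h_i=\tilde H_i+\Theta$, where $\Theta$ is the exceptional divisor and the strict transforms $\tilde H_1,\tilde H_2$ are disjoint. Set
\[h=\tilde H_1+\tilde H_2+\Theta=\sup(h_1,h_2).\]
Then $Q$ maps to $P$, and $H$ pulls back to $h$; so $(Q,2h)\simeq(P,2H)$. Consider the square
\[\begin{CD}
(Q,2h)@>>>(Q,h_1+h)\\
@VVV@VVV\\
(Q,h_2+h)@>>>(Q,h_1+h_2).
\end{CD}\]
Its divisors are obtained from $h_1+h_2$ by adding $\tilde H_1$, $\tilde H_2$ or both: it is an MV square. Over each open subset $Q-\tilde H_i$, two parallel sides are identities. These two open subsets cover $Q$, so $F$ carries the square to a cartesian square.

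Write $(x,y)$ for a point of the interior. By \eqref{e-val}, the homotopy $(x,y,s)\mapsto(x,sy)$ does not change the order of $h_1$, and increases the orders of $h_2$ and of $h$ by at most the order of the pole of $s$. It is therefore admissible both for $(Q,h_1+h)$ and for $(Q,h_1+h_2)$. It contracts the first pair onto $(P_1,2H_1)$ and the second onto $(P_1,H_1)$. Likewise, $(Q,h_2+h)$ contracts onto $(P_2,2H_2)$. By \eqref{e-contr}, we get $G(R,M_1)\oplus G(R,M_2)\iso G(R,M)$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{T1}]
By Proposition \ref{p-add} and Lemma \ref{l-sharp}, $F_+$ has a canonical $\sO$-module structure such that $G=F_+^\sharp$. It is clearly a sheaf. To check \eqref{e-liouville}, we use the blow-up argument of Kelly and Saito \cite{ks}. The blow-up $\tilde P$ of $P$ along the zero section is the projective completion of the line bundle $\Spec\Sym\sO(1)$ over $\P(M)$. By Zariski descent, \eqref{e-liouville} means that the square
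\[\begin{CD}
F(P,mH)@>>>F(\tilde P,mH)\\
@VVV@VVV\\
F(X,\emptyset)@>>>F(\P(M),\emptyset)
\end{CD}\]
is cartesian for $m=2$. Cover $P$ by $P-H$ and by the complement of the zero section. As $\tilde P\to P$ is an isomorphism over the latter, the cone of the top map may be computed over $P-H$, hence does not depend on $m\ge1$. For $m=1$ the vertical maps are isomorphisms by \eqref{e-contr}.
\end{proof}

\begin{rk}\label{r-action}
Let $F$ be graded. By an \emph{action of $A$} on $F$ we mean an $A(R)$-module structure on $F(\sX)$ for each morphism $\sX\to(\Spec R,\emptyset)$, functorially in this morphism. The \emph{projective line formula} is the analogue of \eqref{e-line} for $\sX\otimes(\P^1,\emptyset)\to\sX$. Given an action, $G$ is an $A$-module, so $F_+$ is an $A\otimes\sO$-module by Lemma \ref{l-sharp}. If the projective line formula holds, $F_+$ is an $A$-theory.
\end{rk}

\section{Reduction to a negligibility statement}\label{s-red}

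In this section, we reduce Theorems \ref{T2} and \ref{T4} to Theorems \ref{t-split} and \ref{t-key} below.

\subsection{Negligible functors}

\begin{thm}[Splitting principle]\label{t-split}
For any Liouville sheaf $E$ and any functor $G:\sV\to\Sp$, restriction to line bundles is an isomorphism
\[\Hom_\sV(G,E^\sharp)\iso\Hom_\sL(G,E^\sharp).\]
\end{thm}

\begin{defn}
A functor $G:\sL\to\Sp$ is \emph{negligible} if $\Hom_\sL(G,E^\sharp)=0$ for every Liouville sheaf $E$.
\end{defn}

For $(R,M)\in\sV$, let $B=B(R,M)$ be the henselization of $\Sym_RM$ along the ideal generated by $M$, and let $I=I(R,M)$ be the kernel of $B\to R$. For a presheaf $E$, set
\[E^\flat(R,M)=\fib(E(B)\to E(R)).\]

\begin{lemma}\label{l-negl}\
\begin{enumerate}
\item Negligible functors are stable under shifts, colimits, and tensor product with a presheaf.
\item If $G:\sV\to\Sp$ is reduced and $\partial G=0$, then $G|_\sL$ is negligible.
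\item For any $\sO$-module $F$, the functor on $\sL$
\[(R,L)\mapsto F(R)\otimes_RL\otimes_RI\simeq F(R)\otimes_R(I/L)\]
is negligible.
\item Let $k$ be noetherian of finite dimension. If the presheaf $R\mapsto G(R,R)$ has zero Nisnevich stalks, then $G$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only the last point needs a proof, and it is enough to treat the presheaf $\Sigma^\infty_+\Spec R_0$. In this case, tensoring $G$ with it amounts to replacing $E$ by $E(R_0\otimes_k-)$.

(2) follows from Theorem \ref{t-split} and Lemma \ref{l-lin}.

(3) The isomorphism comes from $I=L\otimes_RB=L\oplus(L\otimes_RI)$. The functor $J(R,M)=M\otimes_RI(R,M)$ is a tensor product of two reduced functors with connective values. So $J^{[j]}$ is $2j$-connective, and $\partial(F\otimes_\sO J)=F\otimes_\sO\partial J=0$. Apply (2).

(4) The fibre of $\sL\to\Alg$ at $R$ is the Picard groupoid of $R$. By left Kan extension, $\Hom_\sL(G,E^\sharp)=\Hom_\sO(G_1,E)$, where
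\[G_1(R)=\colim_{L\in\Pic(R)}G(R,L)\otimes L^{-1}.\]
The stalks of $G_1$ vanish, so its associated sheaf is $0$ by the hypothesis on $k$.
\end{proof}

\begin{lemma}\label{l-Alin}
Let $E$ be an $A$-theory. For any graded $A\otimes\sO$-module $F$, we have $\Hom_{A\otimes\sO}(F,E)\iso\Hom_{\sL,A}(F^\sharp,E^\sharp)$. For any graded $A$-module $G$ on $\sL$ with negligible components, $\Hom_{\sL,A}(G,E^\sharp)=0$.
\end{lemma}

\begin{proof}
Resolve $F$ and $G$ by the bar construction, whose terms are $A^{\otimes r}\otimes F$ and $A^{\otimes r}\otimes G$. The first claim then follows from Lemma \ref{l-sharp} and Theorem \ref{t-split}, the second from Lemma \ref{l-negl} (1).
\end{proof}

\subsection{A residue map}
Let $E$ be an $A$-theory and $(R,L)\in\sL$. Let $P=\P(R\oplus L)$, let $W\subset P$ be the complement of the zero section, and let $U=\Spec B\times_PW$. The square
\[\begin{CD}
U@>>>\Spec B\\
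@VVV@VVV\\
W@>>>P
\end{CD}\]
is a limit of elementary Nisnevich squares, whence a boundary map $\delta:E(U)\to E(P)[1]$. By \eqref{e-line} and Zariski descent, $c(\sO(1))$ induces an isomorphism from $E(n-1)(R)$ to the cone of $E(n)(R)\to E(n)(P)$. Inverting it, we get a map $\int:E(P)[1]\to E'(R)$. If $t$ is a local generator of $L$, the section $\epsilon=t^{-1}\otimes t$ of $\sO_W\otimes_RL$ does not depend on $t$. We define $\tau=\tau_E$ as the composition
\[E^\flat(R,L)\to E(U)\by{\epsilon}E(U)\otimes_RL\by{\delta}E(P)[1]\otimes_RL\by{\int}E'(R)\otimes_RL.\]
This is a morphism $E^\flat\to E'^\sharp$ of $A$-modules on $\sL$, natural in $E$. We also have the morphism $\mu:E^\sharp\to E^\flat$ given by multiplication by $L\subset I$.

When $L=R$, we write $t$ for its generator and set
\[\theta=\{1+t\}\in\pi_1A(1)^\flat(R,R).\]

\begin{lemma}\label{l-res}
For $x\in\pi_*E(R)$, we have $\tau(tx)=\tau(t\theta x)=0$ and $\tau(\theta x)=\pm x$, where the sign only depends on the degree of $x$.
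\end{lemma}

\begin{proof}
The first two classes still come from $E(B)$ after division by $t$, so they are killed by $\delta$. For the third, use the coordinate $s=t^{-1}$ of $W$. The class $\theta$ is defined on the complement in $\P^1_R$ of the two disjoint sections $s=0$ and $s=-1$, which is a Zariski neighbourhood of the zero section. For this neighbourhood, $\int\delta$ is the sum of two maps $\rho_0$ and $\rho_{-1}$, where $\rho_a$ factors through cohomology with supports in $s=a$. The map $\rho_a$ vanishes on classes which extend across $s=a$. As $\theta=\{s+1\}-\{s\}$, we find
\[\tau(\theta x)=\rho_{-1}(s\{s+1\}x)-\rho_0(s\{s\}x).\]
The translation $s\mapsto s+1$ preserves the class of $\sO(1)$, hence commutes with $\int$. Therefore $\rho_{-1}((s+1)\{s+1\}x)=\rho_0(s\{s\}x)$, and
\[\tau(\theta x)=-\rho_{-1}(\{s+1\}x)=-\rho_0(\{s\}x).\]
This is $\pm x$, because $s$ is a transition function of $\sO(\pm1)$.
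\end{proof}

In $T$ we have $dt=\pm(1+t)\theta$. So, for $E=T$ or $T/p$,
\begin{equation}\label{e-dt}
\tau(dt\cdot x)=\pm x.
\end{equation}

\begin{lemma}\label{l-qc}
Let $E$ be a quasi-coherent $A$-theory.
\begin{enumerate}
\item $\tau$ factors through a morphism $\Cone(\mu)\to E'^\sharp$ whose fibre is negligible.
\item If $E(k)=0$, then $E=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of $E$ to $P$ is a quasi-coherent complex. Let $\sQ$ be the cone of $E(R)\otimes_R\sO_P\to E|_P$, and let $\omega=\Omega^1_{P/R}$. By \eqref{e-liouville}, $R\Gamma(P,\sQ(1))=0$. By the semi-orthogonal decomposition of the derived category of a $\P^1$-bundle, this means that
\[N\otimes_R\omega\iso\sQ,\quad\text{where }N=R\Gamma(P,\sQ\otimes\omega^{-1}).\]
Taking cohomology and using $\int$, we get $N\simeq R\Gamma(P,\sQ)[1]\simeq E'(R)$. All this is functorial in $(R,L)$.

(1) The maps $\epsilon$ and $\delta$ are defined for any quasi-coherent complex on $P$, and are natural. Hence $\tau$ factors through
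\[\Cone(E(R)\otimes_RI\to E^\flat)=\sQ(B)=E'(R)\otimes_R\Omega^1_{B/R},\]
on which it is induced by the classical residue $f\,dt\mapsto\pm f(0)\,t$. This is a surjection $\Omega^1_{B/R}\to L$ with kernel $L\otimes_RI$. The fibre of $\Cone(\mu)\to\sQ(B)$ is $E(R)\otimes_R(I/L)$. We conclude by Lemma \ref{l-negl} (3).

(2) The above shows that $E(R)=0$ implies $E(R[t])=0$. Any smooth algebra is locally \'etale over a polynomial algebra.
\end{proof}

\subsection{The reduction}

\begin{thm}\label{t-key}
The morphism $A^\flat\oplus T^\sharp\to T^\flat$ of functors on $\sL$, given by the trace and by $\mu$, has a negligible cone.
\end{thm}

By Lemmas \ref{l-T} and \ref{l-qc} (1), it is equivalent to say that the composition
\begin{equation}\label{e-key}
A^\flat\to T^\flat\by{\tau}T'^\sharp
\end{equation}
has a negligible cone.

\begin{prop}\label{p-red}
Theorems \ref{t-split} and \ref{t-key} imply Theorem \ref{T2} and Corollary \ref{C3}.
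\end{prop}

\begin{proof}
Let $E$ be an $A$-theory. Since we may shift $E$, it suffices to argue on $\pi_0$. View $e\in\pi_0E(0)(k)$ as an $A$-linear map $A\to E$. By Lemma \ref{l-Alin}, composition with \eqref{e-key} is a bijection
\begin{equation}\label{e-bij}
\pi_0\Hom_{A\otimes\sO}(T,E)\iso\pi_0\Hom_{\sL,A}(A^\flat,E'^\sharp).
\end{equation}
By the naturality of $\tau$, it sends $f$ to $\tau_E\circ f(1)^\flat$. Hence $f$ is determined by $f(1)$. Conversely, given $e$, there is an $f$ such that $\tau_E\circ f(1)^\flat=\tau_E\circ e^\flat$. Evaluating at $\theta$ and using Lemma \ref{l-res}, we get $f(1)=e$. This proves the main assertion.

The $A$-theories are the local objects for a set of maps of graded $A\otimes\sO$-modules. They are stable under limits, shifts of the grading and $E\mapsto E(R_0\otimes_k-)$, hence under internal Hom from any module. So the localisation is symmetric monoidal. We have just seen that it inverts $A\otimes\sO\to T$, whence (1). Then (3) follows from Remark \ref{r-action}.

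Quasi-coherent $A$-theories are stable under colimits, so the functor of (2) takes its values in them. Its right adjoint is $E\mapsto E(k)$ by the main assertion. The unit of the adjunction is an isomorphism, and the right adjoint is conservative by Lemma \ref{l-qc} (2). This proves (2).

For Corollary \ref{C3}, we use the main theorem of \cite{ai}: the map from $\Sigma^\infty_+\Pic$ to non-connective $K$-theory is inverted by the symmetric monoidal localisation of Zariski sheaves of $\Sigma^\infty_+\Pic$-modules which enforces Condition (1) of the corollary. As $k$ is regular, the two versions of $K$-theory agree on $\Alg$. Hence $\sO[\Pic]\to K\otimes\sO$ is inverted as well. The sheaves of the corollary therefore form a full subcategory of the $A$-theories of Case (K), and this subcategory contains $\THH$.
\end{proof}

\begin{prop}
Theorems \ref{t-split} and \ref{t-key} imply Theorem \ref{T4}.
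\end{prop}

\begin{proof}
Connes' operator is a map $d:T'\to T$ with $d(1)=0$. It is $A$-linear, because $A\to T$ factors multiplicatively through $\TC^-$ in Case (K), and through Hodge filtered de Rham or Nygaard filtered crystalline cohomology in Case (Z). Consider
\[\pi_0\Hom_A(T,E)\to\pi_0E(0)(k)\oplus\pi_0E'(0)(k),\quad f\mapsto(f(1),\tau f(t)).\]
By Lemma \ref{l-res} and \eqref{e-dt}, it sends $f_0+f_1\circ d$ to $(f_0(1),\pm f_1(1))$. In view of Theorem \ref{T2}, it remains to see that it is injective.

Let $f$ be in the kernel, and let $g=\tau_E\circ f^\flat:T^\flat\to E'^\sharp$. The restriction of $g$ to $A^\flat$ is $\tau_E\circ f(1)^\flat=0$. By Lemma \ref{l-Alin} and Theorem \ref{T2}, its restriction to $T^\sharp$ is determined by $g(t)=0$. So $g=0$ by Theorem \ref{t-key} and Lemma \ref{l-Alin}. Take $L=R$ and compose with multiplication by $\theta$: we get $(\tau_E\circ\theta)\circ f=0$. But $\tau_E\circ\theta$ is an automorphism of the $A$-module $E$ by Lemma \ref{l-res}, so $f=0$.

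In Case (K), $\THH(k)$ and $S^1$ act $K$-linearly on $\THH$, whence a map from the twisted group algebra to $\Lambda$. Both sides are free over $\THH(k)$ on $1$ and $d$. Thus $\Lambda$-modules are $S^1$-equivariant $\THH(k)$-modules, and $\Hom_\Lambda(\THH(k),-)=(-)^{hS^1}$.
\end{proof}

\begin{rk}
The Liouville property cannot be dropped from Theorem \ref{T2}. Let $k=\F_p$ and $E=\HH(-/\F_p)$, on which $\sO$ acts through Frobenius. This is a quasi-coherent $K\otimes\sO$-module verifying \eqref{e-line}. A linear map $\THH\to E$ preserving $1$ would send $x\{x\}+(1-x)\{1-x\}=0$ to $\pm(x^{p-1}-(1-x)^{p-1})\,dx\neq0$.
\end{rk}

\section{The splitting principle}\label{s-split}

The aim of this section is to prove Theorem \ref{t-split}. By the universal property of right Kan extensions, it follows from the next two lemmas.

\begin{lemma}
If $E$ is a Liouville sheaf, $E^\sharp|_{\sV^s}$ is the right Kan extension of $E^\sharp|_\sL$.
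\end{lemma}

\begin{proof}
A morphism in $\sV^s$ from $(R,M)$ to an object $(R_1,L)$ of $\sL$ is the same as a point $\Spec R_1\to\P(M)$, the module $L$ being the pull-back of $\sO(1)$. So the value of the Kan extension at $(R,M)$ is $E(\P(M),\sO(1))$, and the claim is \eqref{e-liouville}.
\end{proof}

The second lemma is a version, for additive functors and a varying ring, of a comparison theorem of Scorichenko in functor homology (see \cite{djament}). The first step of the proof is an argument familiar from higher limits, compare \cite{im}.

\begin{lemma}
For any $\sO$-module $E$, the functor $E^\sharp$ on $\sV$ is the right Kan extension of $E^\sharp|_{\sV^s}$.
\end{lemma}

\begin{proof}
Fix $R$. For $(R,M)\in\sV$, let $\sC_M$ be the category of triples $(R_1,M_1,f)$, where $f:(R,M)\to(R_1,M_1)$ is a morphism of $\sV$; its morphisms are those of $\sV^s$ which are compatible with $f$. Write $E^\sharp$ for the functor $E(R_1)\otimes_{R_1}M_1$ on $\sC_M$, and $X_M$ for its limit. We must show that the natural map $\eta:E(R)\otimes_RM\to X_M$ is an isomorphism.

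We use the following formal fact. If $\Phi$ is an endofunctor of $\sC_M$ and $\nu:\Phi\to\mathrm{id}$ is a natural transformation, then
\begin{equation}\label{e-formal}
X_M\by{\Phi^*}\lim E^\sharp\circ\Phi\by{\nu}X_M\quad\text{is the identity.}
\end{equation}

\emph{The case $M=0$.} Let $\Phi(R_1,M_1)=(R_1,M_1\oplus M_1)$. Then $\Phi^*$ is a map $(a,b):X_0\to X_0\oplus X_0$. The two projections and the sum are three natural surjections $M_1\oplus M_1\to M_1$. By \eqref{e-formal}, $a=1$, $b=1$ and $a+b=1$. Hence $X_0=0$.

\emph{The general case.} Define $\Psi:\sC_0\to\sC_M$ by
\[\Psi(R_1,M_1)=(R_1,M_1\oplus(R_1\otimes_RM),(0,1)).\]
The projection from $\sC_0$ to the category of objects of $\Alg$ under $R$ has the right adjoint $R_1\mapsto(R_1,0)$, so restriction along it preserves limits. Therefore
\[\lim E^\sharp\circ\Psi=X_0\oplus(E(R)\otimes_RM)=E(R)\otimes_RM,\]
and $\Psi^*\circ\eta$ is the identity. Now let $\Phi$ be the composition of the forgetful functor $\sC_M\to\sC_0$ with $\Psi$. The surjections
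\[(1,f):M_1\oplus(R_1\otimes_RM)\to M_1\]
define a natural transformation $\Phi\to\mathrm{id}$. As $\Phi^*$ factors through $\Psi^*$, \eqref{e-formal} shows that $\Psi^*$ has a left inverse. So $\Psi^*$ and $\eta$ are isomorphisms.
\end{proof}

\section{Linearisation of the trace}\label{s-key}

This section is devoted to the proof of Theorem \ref{t-key}.

\subsection{The case of $K$-theory}\label{s-K}
For a connective augmented commutative $R$-algebra $S$ with augmentation ideal $J$, set
\[C(S)=\Cone\big(K(S,J)\oplus(\THH(R)\otimes_RJ)\to\THH(S,J)\big),\]
where $K(S,J)$ and $\THH(S,J)$ are the relative spectra. We use the theorem of Dundas and McCarthy \cite{dm}, \cite[Ch. 5]{dgm} in the following form.
\begin{quote}
If $N$ is a $j$-connective $R$-module, $j\ge1$, then $C(R\oplus N)$ is $(2j-\kappa)$-connective, where $\kappa$ does not depend on $j$ and $N$.
\end{quote}
Indeed, in this range the relative $\THH$ of the trivial square-zero extension is $S^1_+\otimes\THH(R)\otimes_RN$. The second summand corresponds to the base point of $S^1$, and their theorem says that relative $K$-theory maps isomorphically onto the quotient.

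Let $G(R,M)=C(B(R,M))$. By Lemma \ref{l-negl} (2) and (3), it suffices to show that $\partial G=0$. Let $B^{[j]}$ be the realisation of the $j$-fold simplicial ring $B(R,M\otimes S^1_\bullet\otimes\dots\otimes S^1_\bullet)$. Its augmentation ideal $I^{[j]}$ is $j$-connective.

We claim that $G^{[j]}(R,M)=C(B^{[j]})$. For the terms involving $\THH$, this holds because $\THH$ commutes with realisations. For $K$, note that $I$ lies in the Jacobson radical of $B$ in each simplicial degree. Hence $K_0(B)=K_0(R)$ and $GL(B)=GL(R)\ltimes(1+M_\infty(I))$. So $BGL$ commutes with the realisation, and so does its plus construction.

The augmentation ideal $N$ of $\tau_{\le2j-1}B^{[j]}$ has its homotopy in degrees $j,\dots,2j-1$. This truncation is therefore the trivial square-zero extension $R\oplus N$ \cite[\S7.4.1]{ha}. The map $B^{[j]}\to R\oplus N$ has a $2j$-connective fibre, hence so have the maps induced on $K$ and $\THH$. It follows that the connectivity of $G^{[j]}[-j]$ tends to infinity. This finishes the proof in Case (K).

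\subsection{Review of syntomic cohomology}
From now on we are in Case (Z). Fix $n\ge0$ and a prime $p$. For a ring $S$ and $0\le a\le b$, let $N^{a,b}(S)$ be the quotient $\sN^{\ge a}/\sN^{\ge b}$ of the Nygaard filtration on the $n$-th Breuil-Kisin twist of the absolute prismatic cohomology of $S$, reduced modulo $p$ and shifted by $2n$. Let $\Sigma(S)=\F_p(n)(S)[2n]$ be the syntomic complex of \cite{bms}, extended to all rings as in \cite[\S5]{ammn}. These functors commute with filtering colimits. We need the following facts.
\begin{enumerate}
\item[(S1)] $N^{i,i+1}=\ol T_i:=(T(i)/p)[2n-2i]$. The connecting maps $d:\ol T_i\to\ol T_{i+1}[1]$ verify the Leibniz rule $d(fx)=df\cdot x+f\,dx$ for $f\in S$ (the filtration is multiplicative) \cite[Th. 1.12]{bms}.
\item[(S2)] For $b\gg0$, and compatibly with $b$,
\[\Sigma=\fib(\varphi-\mathrm{can}:N^{n,b}\to N^{0,b})\]
\cite[Lemma 7.22]{bms}, \cite[\S5]{ammn}.
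\item[(S3)] The trace $A(n)/p\to\ol T_n$ factors as $A(n)/p\to\Sigma\to N^{n,b}\to\ol T_n$, by its construction in \cite{bouis}.
\item[(S4)] Let $S$ be a henselian local ind-smooth $k$-algebra. Then $\Z(n)(S)/p$ is $\tau^{\le n}\F_p(n)(S)$ if the residue characteristic is $p$, and is $\tau^{\le n}R\Gamma_{\text{\'et}}(S,\mu_p^{\otimes n})$ otherwise \cite[Th. B]{bk}.
\item[(S5)] For a henselian pair $(S,J)$, the fibre of $\F_p(n)(S)\to\F_p(n)(S/J)$ lies in cohomological degrees $\le n$ \cite[Th. 5.2]{ammn}.
\item[(S6)] Rationally, the Adams operations split the motivic filtrations, and the trace $K_\Q\to\THH_\Q$ is the direct sum of the maps $A(i)_\Q\to T(i)_\Q=L\Omega^i_\Q[i]$ \cite{chw,em,bouis}.
\end{enumerate}

\subsection{Key Proposition}

\begin{prop}\label{p-syn}
The composition $\Sigma^\flat\to\ol T_n^\flat\by{\tau}\ol T_{n-1}^\sharp[-1]$ has a negligible cone.
\end{prop}

\begin{proof}
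Fix a Liouville sheaf $E$, and write $h(G)=\Hom_\sL(G,E^\sharp)$. Set
\[Y_i=h(\ol T_i^\flat),\qquad Z_i=h(\ol T_i^\sharp),\qquad Y^a=\colim_bh((N^{a,b})^\flat).\]
Lemma \ref{l-qc} (1), applied to $T/p$, gives fibre sequences
\[Z_{i-1}[1]\by{\tau^*}Y_i\by{\mu^*}Z_i.\]
The composition $\tau\circ d\circ\mu$ is an automorphism of $\ol T_i^\sharp$. Indeed, this may be checked when $L$ is trivial, and then (S1), Lemma \ref{l-res} and \eqref{e-dt} give
\[\tau d(tx)=\tau(dt\cdot x)+\tau(t\,dx)=\pm x.\]
So $\mu^*d^*\tau^*$ is an automorphism of $Z_i$. It follows that $\tau^*$ and $d^*\tau^*$ are injective on homotopy groups, and that
\begin{equation}\label{e-dec}
\pi_*Y_i=\tau^*\pi_*(Z_{i-1}[1])\oplus d^*\tau^*\pi_*Z_i.
\end{equation}

The spectrum $Y^a$ has an exhaustive increasing filtration with quotients $Y_i$, $i\ge a$. The first differential of its spectral sequence is $d^*$. Since $d^*d^*=0$, \eqref{e-dec} shows that the second page is concentrated in filtration $a$, where it is $\tau^*\pi_*(Z_{a-1}[1])$. Therefore the composition
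\[Z_{a-1}[1]\by{\tau^*}Y_a\to Y^a\]
is an isomorphism. In particular $Y^0=0$, because $T(-1)=0$. By (S2), we have a cofibre sequence $Y^0\to Y^n\to h(\Sigma^\flat)$. Hence $Z_{n-1}[1]\iso h(\Sigma^\flat)$, which is the claim.
\end{proof}

\subsection{End of proof of Theorem \ref{t-key}}
Let $G$ be the component of degree $n$ of the cone of \eqref{e-key}. The cone of $G\to G\otimes\Q$ is built from the $G/p$ by extensions and colimits. It is therefore enough to show that $G\otimes\Q$ and all the $G/p$ are negligible.

By (S6), the cone of $A(n)^\flat\oplus T(n)^\sharp\to T(n)^\flat$ is rationally a direct summand of the corresponding cone in Case (K). So $G\otimes\Q$ is negligible by \S\ref{s-K} and Lemma \ref{l-qc} (1).

For $G/p$, by (S3) and Proposition \ref{p-syn}, it suffices to show that the cone of $A(n)^\flat/p\to\Sigma^\flat$ is negligible. We apply Lemma \ref{l-negl} (4). Let $R$ be a henselian local ring of a smooth $k$-scheme. Then $B=B(R,R)$ is henselian local, with the same residue field. If $p$ is invertible in $R$, then $\Sigma^\flat$ vanishes at $R$, and so does $A(n)^\flat/p$ by (S4). Otherwise, since $B\to R$ is split, (S4) identifies $A(n)^\flat/p$ with the $2n$-th shift of the truncation $\tau^{\le n}$ of the fibre of $\F_p(n)(B)\to\F_p(n)(R)$. This is $\Sigma^\flat$ by (S5).

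This completes the proof of Theorem \ref{t-key}, hence of Theorem \ref{T2}, Corollary \ref{C3} and Theorem \ref{T4}.\qed

\appendix

\section{Elementary lemmas on additive functors}\label{s-app}

The results of this appendix are standard for a fixed ring; we need them with the ring varying. For a pointed finite set $S$, write $M\otimes S=M^{S-\{*\}}$. Let $S^1_\bullet$ be the pointed simplicial circle. For a reduced functor $G:\sV\to\Sp$, set
\[G^{[1]}(R,M)=|G(R,M\otimes S^1_\bullet)|,\qquad G^{[j+1]}=(G^{[j]})^{[1]}.\]
The inclusions of the summands define maps
\begin{equation}\label{e-ass}
\bigoplus_{S-\{*\}}G(R,M)\to G(R,M\otimes S),
\end{equation}
whence $G[1]\to G^{[1]}$. We set $\partial G=\colim_jG^{[j]}[-j]$. The functor $\partial$ commutes with colimits, and $G\iso\partial G$ if $G$ is additive. If $G$ has connective values, $G^{[j]}$ has $j$-connective values, because the simplicial object defining $G^{[1]}$ vanishes in degree $0$.

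\begin{lemma}\label{l-lin}
For any $\sO$-module $E$ and any reduced $G$, we have $\Hom_\sV(\partial G,E^\sharp)\iso\Hom_\sV(G,E^\sharp)$.
\end{lemma}

\begin{proof}
It suffices to show that $\Hom_\sV(-,E^\sharp)$ inverts \eqref{e-ass}. The endofunctor $\Delta(R,M)=(R,M^r)$ of $\sV$ is adjoint to itself. Hence
\[\Hom_\sV(G\circ\Delta,E^\sharp)\simeq\Hom_\sV(G,E^\sharp\circ\Delta)=\Hom_\sV(G,E^\sharp)^r.\]
From right to left, this isomorphism is induced by the projections $G\circ\Delta\to G^r$, and \eqref{e-ass} is a section of this map.
\end{proof}

\begin{lemma}\label{l-sharp}
The functor $E\mapsto E^\sharp$ is an equivalence from $\sO$-modules to additive functors $\sV\to\Sp$. It commutes with colimits and with tensor product by a presheaf.
\end{lemma}

\begin{proof}
The last sentence is clear. For $(R_0,M_0)\in\sV$, set
\[F(R)=\bigoplus_{R_0\to R}R\otimes_{R_0}M_0^\vee,\qquad H(R,M)=\bigoplus_{R_0\to R}\Sigma^\infty(M\otimes_{R_0}M_0^\vee),\]
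where $M\otimes_{R_0}M_0^\vee$ is viewed as a pointed set. By Yoneda's lemma, $\Hom_\sO(F,E)=E^\sharp(R_0,M_0)$, and $\Hom_\sV(H,G)=G(R_0,M_0)$ for $G$ reduced. So the $F$'s generate the $\sO$-modules, and the $H$'s generate the reduced functors, under shifts and colimits.

For an abelian group $\pi$, the colimit of the $\Sigma^\infty K(\pi,j)[-j]$ is the Eilenberg-Mac Lane spectrum of $\pi$. Hence the obvious map $H\to F^\sharp$ induces $\partial H\iso F^\sharp$. By Lemma \ref{l-lin},
\[\Hom_\sV(F^\sharp,E^\sharp)=\Hom_\sV(H,E^\sharp)=\Hom_\sO(F,E),\]
which gives full faithfulness. The essential image is stable under colimits and contains the $\partial H$. It therefore contains $\partial G$ for every reduced $G$, hence every additive functor.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ai} T. Annala, R. Iwasa {\it Motivic spectra and universality of $K$-theory}, \url{https://arxiv.org/abs/2204.03434}.
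\bibitem{ammn} B. Antieau, A. Mathew, M. Morrow, T. Nikolaus {\it On the Beilinson fiber square}, Duke Math. J. {\bf 171} (2022), 3707--3806.
\bibitem{bl} B. Bhatt, J. Lurie {\it Absolute prismatic cohomology}, \url{https://arxiv.org/abs/2201.06120}.
\bibitem{bms} B. Bhatt, M. Morrow, P. Scholze {\it Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. math. I.H.\'E.S. {\bf 129} (2019), 199--310.
\bibitem{be} S. Bloch, H. Esnault {\it The additive dilogarithm}, Doc. Math., Extra Vol. Kato (2003), 131--155.
\bibitem{bouis} T. Bouis {\it Motivic cohomology of mixed characteristic schemes}, \url{https://arxiv.org/abs/2412.06635}.
\bibitem{bk} T. Bouis, A. Kundu {\it Beilinson--Lichtenbaum phenomenon for motivic cohomology}, \url{https://arxiv.org/abs/2506.09910}.
\bibitem{chw} G. Corti\~nas, C. Haesemeyer, C. Weibel {\it Infinitesimal cohomology and the Chern character to negative cyclic homology}, Math. Ann. {\bf 344} (2009), 891--922.
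\bibitem{djament} A. Djament {\it Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, \url{https://arxiv.org/abs/1104.1507}.
\bibitem{dgm} B. I. Dundas, T. Goodwillie, R. McCarthy The local structure of algebraic $K$-theory, Algebra and Applications {\bf 18}, Springer, 2013.
\bibitem{dm} B. I. Dundas, R. McCarthy {\it Stable $K$-theory and topological Hochschild homology}, Ann. of Math. {\bf 140} (1994), 685--701.
\bibitem{em} E. Elmanto, M. Morrow {\it Motivic cohomology of equicharacteristic schemes}, \url{https://arxiv.org/abs/2309.08463}.
\bibitem{im} S. O. Ivanov, R. Mikhailov {\it A higher limit approach to homology theories}, J. Pure Appl. Algebra {\bf 219} (2015), 1915--1939.
\bibitem{km} B. Kahn, H. Miyazaki {\it Mayer-Vietoris triangles for motives with modulus}, preprint, 2018.
\bibitem{kmsy} B. Kahn, H. Miyazaki, S. Saito, T. Yamazaki {\it Motives with modulus, III: The categories of motives}, \url{https://arxiv.org/abs/2011.11859}.
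\bibitem{ks} S. Kelly, S. Saito {\it Smooth blowup square for motives with modulus}, Bull. Pol. Acad. Sci. Math. {\bf 69} (2021), 97--106.
\bibitem{kom} J. Koizumi, H. Miyazaki {\it A motivic construction of the de Rham-Witt complex}, J. Pure Appl. Algebra {\bf 228} (2024).
\bibitem{ha} J. Lurie Higher algebra, 2017.
\bibitem{morin} B. Morin {\it Topological Hochschild homology and Zeta-values}, \url{https://arxiv.org/abs/2011.11549}.
\bibitem{ramzi} M. Ramzi {\it On endomorphisms of topological Hochschild homology}, \url{https://arxiv.org/abs/2503.04438}.
\bibitem{rulling} K. R\"ulling {\it Additive Chow groups with higher modulus and the generalized de Rham-Witt complex}, \url{https://arxiv.org/abs/math/0503214}.
\bibitem{voetri} V. Voevodsky {\it Triangulated categories of motives over a field}, {\it in} Cycles, transfers, and motivic homology theories, Annals of Math. Studies {\bf 143}, Princeton University Press, 2000, 188--238.
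\end{thebibliography}
\end{document}
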